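# Clairvoyant scheduling of $(1-o(1))d$ random walks on graphs of minimum degree $d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tokens on a graph follow independent random walks. A demon who knows all the walks in advance decides which token moves next, and tries to avoid collisions forever. Gács, and later Basu, Sidoravicius and Sly, proved that two tokens can be scheduled with positive probability on a sufficiently large complete graph. We prove this for $(1-\delta)d$ tokens on every graph of large minimum degree $d$, which is asymptotically optimal. Moreover, with probability tending to one, the only obstruction is a deadlock at the first step. In particular, the probability that $\lambda M$ tokens can be scheduled forever on $K_M$ tends to $(1-\lambda)e^{\lambda}$. We also treat sparse graphs, including cubic graphs of large girth.

## 1. Introduction

Graphs are finite, simple and connected, and $\mathbb N=\{0,1,\dots\}$. Let $X^1,\dots,X^k$ be independent simple random walks on a graph $G$. A site $u\in\mathbb N^k$ is *open* if the vertices $X^1_{u_1},\dots,X^k_{u_k}$ are distinct. It is *reachable* if there is a path of open sites from $0$ to $u$ in which each step increases one coordinate by one. The walks are *schedulable* if there is an infinite such path along which every coordinate tends to infinity.

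Almost surely, the walks are schedulable as soon as infinitely many sites are reachable. Indeed, König's lemma gives an infinite path. No token can rest forever along it, because each walk visits every vertex infinitely often.

### Previous work

The problem comes from Coppersmith, Tetali and Winkler [6]. Winkler asked on which graphs two walks are schedulable with positive probability; see [8, 9]. Paths and cycles fail [1, 11]. Gács [8] proved that $K_M$ succeeds for large $M$, and Basu, Sidoravicius and Sly [4] gave a second proof, building on [5]. Both proofs are long multiscale arguments. A basic difficulty is that the probability of being blocked far from the origin decays only polynomially [7].

The authors of [4] suggest that their proof might extend to some other graphs and to several walks. To my knowledge, no positive result has been proved for three or more walks, or for simple random walks on a graph that is not complete. More is known for variants in which tokens may move backwards [3, 11], edges are directed or coloured [1], or the walks are dependent [2].

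### Results

A *deadlock* is a cyclic sequence of distinct tokens in which the first step of each token leads to the starting vertex of the next. No token in a deadlock can ever move.

**Theorem 1.** Fix $\delta\in(0,1)$. Let $G$ have minimum degree at least $d$, and start $k\le(1-\delta)d$ walks at any distinct vertices. As $d\to\infty$, uniformly in $G$, $k$ and the starting vertices,
$$
\mathbb P(\text{there is no deadlock, but the walks are not schedulable})\le d^{-1+o(1)}.
$$
For large $d$, the walks are schedulable with probability at least a constant $c(\delta)>0$.

The expected number of deadlocks is at most $\sum_{n\ge2}(k/d)^n/n$. So $o(d)$ walks are schedulable with probability tending to one.

**Corollary 2.** Start $k\le M$ walks at distinct vertices of $K_M$. As $M\to\infty$, uniformly in $k$,
$$
\mathbb P(\text{the walks are schedulable})=\Big(1-\frac kM\Big)e^{k/M}+o(1).
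$$

*Proof.* There is no deadlock exactly when the first steps form a forest rooted at the $M-k$ empty vertices. By Cayley's formula this has probability $(M-k)M^{k-1}/(M-1)^k$. Apply Theorem 1 when $k\le(1-\delta)(M-1)$. For larger $k$ this probability is $O(\delta)+o(1)$. ∎

The corollary also holds for the i.i.d. uniform sequences of [4], conditioned to start at distinct vertices, since deleting consecutive repetitions does not affect schedulability.

The second theorem does not need large degrees. Write $p_t$ for the $t$-step transition probabilities.

**Theorem 3.** Let $s$ be an integer larger than a certain absolute constant, and suppose that $p_s(w,w')\le s^{-400}$ for all vertices $w,w'$. Then $k\le s$ walks with independent stationary starting points are schedulable with probability at least $1-3/s$.

For example, let $G$ have minimum degree at least $3$ and large girth $g$, and put $t=\lfloor g/2\rfloor-1$. For $t$ steps a walk stays in a tree, where each step approaches a given vertex with probability at most $1/3$. Hence $\max p_t\le(2\sqrt2/3)^t$. Since $\max p_t$ is nonincreasing in $t$, Theorem 3 schedules $e^{\Omega(g)}$ walks.

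All constants in this paper are very large. Winkler's conjecture that two walks can be scheduled on $K_4$ is not settled here.

### Method

Sections 2 and 3 prove a general survival criterion for processes that read from $k$ independent sequences. It uses neither planarity nor locality, and it depends only polynomially on $k$. Section 4 deduces Theorem 3, which contains the theorem of [4, 8]. Section 5 proves Theorem 1 by letting tokens push one another and then repairing the illegal moves.

Three ideas come from [4, 5, 8]: doubly exponential scales, power-law tails for conditional crossing probabilities, and crossing a bad stretch of one sequence by trying many alignments. The closure step in Lemma 10 resembles an argument of Łuczak [10]. No result of these papers is used.

## 2. A survival criterion

Let $X^1,\dots,X^k$ be independent random sequences over a finite alphabet, called *tapes*. Each tape may have an arbitrary law. Vectors are compared coordinatewise, and a scalar used as a vector is a multiple of $(1,\dots,1)$. Let $e_a$ be the unit vectors.

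For $u\in\mathbb N^k$, let $\mathcal F_u$ be generated by the prefixes $(X^a_0,\dots,X^a_{u_a})$, $1\le a\le k$. A *state* $x$ with *position* $|x|=u$ is a possible value of this tuple of prefixes. Write $[x]$ for the event that $x$ occurs, and $\mathbb P_x=\mathbb P(\,\cdot\mid[x])$. The tapes remain independent under $\mathbb P_x$.

Fix any set of states, and call them *live*. A *probe from $x$* is a finite set of live states extending $x$ whose events are pairwise disjoint. It *succeeds* if one of its states occurs. It *lies in* a box if all its positions do. We use three operations.

* **Composition.** Replacing each state $y$ of a probe by a probe from $y$ gives a probe.
* **Restriction.** If all positions are at least $u$ and $E\in\mathcal F_u$, keep the states $y$ with $[y]\subset E$. The new probe succeeds exactly when the old one succeeds and $E$ occurs.
* **Merging.** Suppose that in a list of probes, every position in a later probe is at least every position in an earlier one. Keep the states that extend no state of an earlier probe. This gives a probe that succeeds exactly when some probe in the list does.

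Fix $c\in(0,1/2]$ and an integer $s_0$. For an integer scale $s$, put
$$
r=s^{40},\qquad \ell=s^2r.
$$

**Property $\mathsf P(s)$.** For every live $x$ there is an event $I_s(x)\subset[x]$ in $\mathcal F_{|x|+r}$, with $\mathbb P_x(I_s(x))\ge c$, such that the following holds. For each integer vector $v$ with $\|v-\ell\|_\infty\le3sr$, there is a probe $\Pi_s(x,v)$ from $x$, lying in $[\,|x|+v,\ |x|+v+r\,]$, with
$$
\mathbb P_x\big(I_s(x)\text{ occurs and }\Pi_s(x,v)\text{ fails}\big)\le s^{-120}.
$$
We say that $x$ *ignites* if $I_s(x)$ occurs.

An *$(a,z)$-probe* from $x$ is a probe all of whose states $y$ satisfy
$$
|y|_a=|x|_a+z,\qquad |y|\le|x|+s_0z.
$$
Let $S^a_z(x)$ be the maximum of $\mathbb P_x(\Pi\text{ succeeds}\mid X^a)$ over such probes. It is a function of the next $z$ letters of tape $a$. Different values of these letters are disjoint events, so one probe attains the maximum for all of them. Call it the *$(a,z)$-jump* from $x$. For live $x$ we have $S^a_0(x)=1$.

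**Theorem 4.** Let $s_0$ be sufficiently large in terms of $c$ alone, and let $k\le s_0$. Suppose the following for every live $x$ and every $a$.

* **(A)** $\mathsf P(s_0)$ holds, with $\mathbb P_x(I_{s_0}(x)\mid X^a)\ge2c$ almost surely.
* **(B)** $S^a_1(x)\ge c$ almost surely, and $\mathbb P_x\big(\min_{z\le s_0^{50}}S^a_z(x)<c\big)\le1/s_0$.

Then, for every live $x$,
$$
\mathbb P_x\big(I_{s_0}(x)\text{ occurs, but only finitely many live states occur}\big)\le 2/s_0 .
$$

## 3. Proof of the criterion

Put $s_{n+1}=\lceil s_n^{5/4}\rceil$, so that $\sum_n1/s_n\le2/s_0$. We prove by induction that $\mathsf P(s_n)$ and $\mathsf W(s_n)$ hold, where
$$
\mathsf W(s):\qquad \mathbb P_x\Big(\min_{z\le s^{50}}S^a_z(x)<c\Big)\le\tfrac12c^{800}\quad\text{for all live }x\text{ and all }a.
$$
Both hold at $s_0$. Assume them at $s=s_n$, and write $s',r',\ell'$ for the parameters at the next scale.

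### 3.1 A negative moment

**Lemma 5.** For all live $x$, all $a$ and all $z\le s^{50}$, we have $\mathbb E_x\,S^a_z(x)^{-400}\le2c^{-400}$.

*Proof.* Use induction on $z$, simultaneously for all live $x$. The case $z=0$ is trivial. Let $\tau$ be the first $t$ with $S^a_t(x)<c$. The event $\tau>z$ contributes at most $c^{-400}$.

For $1\le t\le z$, condition on a value of the next $t$ letters of tape $a$ for which $\tau=t$. Compose the $(a,t-1)$-jump from $x$ with $(a,1)$-jumps. By (B), the states $y$ of the resulting probe have conditional probabilities $p_y$ whose sum $p$ is at least $c^2$.

Composing further with $(a,z-t)$-jumps gives
$$
S^a_z(x)\ge\sum_yp_yS^a_{z-t}(y)
$$
as functions of $X^a$. By Jensen's inequality,
$$
S^a_z(x)^{-400}\le c^{-800}\sum_y\frac{p_y}{p}\,S^a_{z-t}(y)^{-400}.
$$
When $p_y>0$, the conditional law of $X^a$ is its law under $\mathbb P_y$. So the conditional expectation is at most $c^{-800}\cdot2c^{-400}$. By $\mathsf W(s)$, the event $\tau\le z$ therefore contributes at most $c^{-400}$. ∎

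### 3.2 Runs

A *stream* is a list of $s$ probes in which every position of a later probe is at least $r$ plus every position of an earlier one. A state of a later probe determines which earlier states occur and ignite. Hence, if all positions are at least $u$, successive conditioning gives
$$
\mathbb P(\text{all $s$ probes succeed and none of their states ignites}\mid\mathcal F_u)\le(1-c)^s. \tag{1}
$$

A *course* is a sequence $\gamma(t)\in\mathbb N^k$ with $\|\gamma(t+1)-\gamma(t)-\ell\|_\infty\le sr$. We define the *run* from a live state $x$ along a course with $\gamma(0)=|x|$.

At time $0$, the run is *alive* if $x$ ignites, and then $x$ is its *leader*. At each time $t\ge1$ it has a stream $\Sigma_{t,0},\dots,\Sigma_{t,s-1}$, where $\Sigma_{t,i}$ lies in $[\gamma(t)+2ir,\ \gamma(t)+2ir+r]$. The run is alive at $t$ if all these probes succeed. In that case its leader is the first state in the stream that ignites, if there is one. The leader is determined by $\mathcal F_{\gamma(t)+2sr}$.

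To form $\Sigma_{t+1,i}$, take for each possible leader $y$ the probe
$$
\Pi_s\big(y,\ \gamma(t+1)+2ir-|y|\big),
$$
restrict it to the event that $y$ is the leader at time $t$, and take the union over $y$. The displacement used here is within $3sr$ of $\ell$, as required.

We call $\Sigma_{t,0}$ the *output* at time $t$. The run *breaks at $t$* if it is alive at $t$ but not at $t+1$.

**Lemma 6.** The event that the run breaks at $t$ lies in $\mathcal F_{\gamma(t)+2\ell}$. Its conditional probability given $\mathcal F_{\gamma(t)}$ is at most $\eta:=s^{-117}$.

*Proof.* Measurability is immediate. If the run breaks at $t$, then either there is no leader, or some state at time $t$ ignites and one of its $s$ probes fails. By (1) and $\mathsf P(s)$, this has conditional probability at most $(1-c)^s+s^2s^{-120}$. ∎

### 3.3 Lanes

Fix a live $x$, work under $\mathbb P_x$, and measure positions from $|x|$. Put
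$$
t_0=s^6,\qquad h=s^2\ell=s^4r.
$$
A *spine* is a course $\gamma$ with $\gamma(t)=t\ell$ for $t\le t_0$. Given a spine and an integer vector $0\le f\le s^7r$, *lane $f$* is the run from $x$ along the course $\gamma(t)+\min(f,tsr)$, where the minimum is coordinatewise. For $t\ge t_0$ this course is $\gamma(t)+f$. We use the following lanes, at most $2s^3$ in all:
$$
f_a=h\sum_{b>a}e_b\quad(0\le a\le k),\qquad
g_{a,i}=(i+1)h\sum_{b\ne a}e_b\quad(1\le a\le k,\ 1\le i\le s^2).
$$

Define $I_{s'}(x)$ as the event that all these lanes are alive at time $t_0$. It does not depend on the spine, and it lies in $\mathcal F_{r'}$ because $r'\ge s^{50}$. By Lemma 6,
$$
I_{s'}(x)\subset I_s(x),\qquad \mathbb P_x\big(I_s(x)\setminus I_{s'}(x)\big)\le2s^9\eta\le1/s. \tag{2}
$$
Using (2) at all scales so far, $\mathbb P_x(I_{s'}(x))\ge2c-2/s_0\ge c$.

The lanes $g_{a,i}$ give many attempts at crossing the same stretch of tape $a$.

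**Lemma 7.** Let $t\ge t_0$, let $J$ consist of $s$ consecutive integers in $[1,s^2]$, and let $z$ be an integer with $r\le z-\gamma_a(t)\le5\ell$. There is a probe $\Lambda$ from $x$ whose states satisfy $|y|_a=z$ and
$$
(\min J+1)h\le|y|_b-\gamma_b(t)\le(\max J+\tfrac32)h\qquad(b\ne a),
$$
such that
$$
\mathbb P_x\big(\text{all lanes }g_{a,i},\ i\in J,\text{ are alive at }t,\text{ and }\Lambda\text{ fails}\big)\le s^{-198}.
$$

*Proof.* For $i\in J$, take the output of lane $g_{a,i}$ at time $t$ and replace each state $y$ by its $(a,z-|y|_a)$-jump. Since $r+5s\ell\le h/2$, the resulting probes are ordered and satisfy the stated bounds. Merge them to get $\Lambda$.

Call an output state $y$ *unlucky* if $S^a_{z-|y|_a}(y)<s^{-1/2}$. By Lemma 5, the probability that an unlucky state occurs in one of the $s$ outputs is at most $2c^{-400}s^{-199}$.

Now condition on $X^a$. A state of the $i$th output then determines the outcomes of all earlier outputs and their jumps. So the conditional probability that all outputs succeed with lucky states, while all their jumps fail, is at most $(1-s^{-1/2})^s$. ∎

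### 3.4 Proof of $\mathsf W(s')$

Fix $a$ and use the spine $\gamma(t)=t\ell$. For $s^{50}<z\le s'^{50}$, apply Lemma 7 with $t=\lfloor z/\ell\rfloor-1$ and $J=\{1,\dots,s\}$. The resulting probe $\Lambda_z$ has all positions at most $2z$, so it is an $(a,z)$-probe. Since $s'^{50}\le s^{63}$,
$$
\mathbb P_x\big(I_s(x)\text{ occurs and one of these }\Lambda_z\text{ fails}\big)\le s\cdot s^{21}\eta+s^{63}s^{-198}\le1/s. \tag{3}
$$

Collect these probes over all scales so far. Let $E$ be the event that $I_{s_0}(x)$ occurs and some $\Lambda_z$ with $s_0^{50}<z\le s'^{50}$ fails. By (2) and (3), $\mathbb P_x(E)\le4/s_0$. By (A), for all such $z$,
$$
S^a_z(x)\ge2c-\mathbb P_x(E\mid X^a).
$$
Markov's inequality and (B) bound the probability in $\mathsf W(s')$ by $4/(cs_0)+1/s_0\le\frac12c^{800}$.

### 3.5 Proof of $\mathsf P(s')$

The idea is as follows. If all the lanes $f_a$ break, their breaking times identify one tape that is responsible. We then cross the bad stretch of that tape using Lemma 7.

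Let $\|v-\ell'\|_\infty\le3s'r'$, and put $T=\lfloor\ell'/\ell\rfloor\sim s^{10.5}$. We have $\|v-T\ell\|_\infty=O(s^{51.25})$, whereas $(T-t_0)sr\sim s^{51.5}$. So there is a spine with $\gamma(t)=v+(t-T)\ell$ for $t\ge T$. Put
$$
T_j=T+(j+1)s^5\qquad(0\le j\le k+ks).
$$
These times are at most $N:=s^{11}$.

For each $j$ we construct a *candidate* probe lying within $3s^6r$ of $\gamma(T_j)=v+(j+1)s^7r$ in every coordinate. The candidates are then ordered and lie in $[v,v+r']$. Merging them defines $\Pi_{s'}(x,v)$.

**The candidates.** For $0\le a\le k$, candidate $a$ is the output of lane $f_a$ at time $T_a$.

For $1\le a\le k$ and $t_0+3\le t<T_a$, let $F_{a,t}$ be the event that lane $f_a$ breaks at $t$. For $1\le n\le s$, let $\Lambda_{a,t,n}$ be the probe of Lemma 7 at time $t-2$, with
$$
J=\{(n-1)s+1,\dots,ns\},\qquad z=\gamma_a(t)+2\ell+nr.
$$
As $n$ varies these probes form a stream. Their positions are at least $\gamma(t)+f_a+2\ell$, so their states determine $F_{a,t}$.

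From each $y\in\Lambda_{a,t,n}$ with $[y]\subset F_{a,t}$, start a run at time $t$ along the course $t'\mapsto|y|+\gamma(t')-\gamma(t)$. Take its output at time $T_j$, where $j=k+(a-1)s+n$. Candidate $j$ is the union of these outputs over $y$ and $t$. It is a probe because the events $F_{a,t}$ are disjoint for different $t$. It lies in the required box because $\||y|-\gamma(t)\|_\infty\le2s^6r$.

**The failure probability.** Suppose that $I_{s'}(x)$ occurs and all candidates fail. Then each lane $f_a$ breaks at some time $\tau_a\in[t_0,T_a)$.

*Case 1: $\tau_k\le\tau_0+2k$.* Here $f_k=0$, $f_0=h$ and $\gamma(\tau_k)+2\ell\le\gamma(\tau_0)+h$. For fixed values of the two times, the break of lane $f_k$ is therefore determined by $\mathcal F_{\gamma(\tau_0)+f_0}$. By Lemma 6, this case has probability at most $N^2\eta^2=s^{-212}$.

*Case 2: $\tau_a\ge\tau_{a-1}+3$ for some $a\geq1$.* Fix $a$ and the value $t$ of $\tau_a$. There are at most $sN=s^{12}$ choices. Put $u=\gamma(t)+f_a$ and $F=F_{a,t}$, and define
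$$
\begin{aligned}
E&=\{\text{lane }f_{a-1}\text{ breaks at a time in }[t_0,t-3]\},\\
E'&=\{\text{some lane }g_{a,i}\text{ breaks at a time in }[t_0,t-3]\}.
\end{aligned}
$$
Both $E$ and $F$ occur in this case.

Since $\gamma(t-3)+2\ell\le\gamma(t)$ and $f_{a-1}=f_a+he_a$, we have $E\in\mathcal F_{u+he_a}$. The event $E'$ involves tape $a$ only up to $\gamma_a(t)=u_a$. Thus, given $\mathcal F_u$, the event $E$ depends only on tape $a$ and $E'$ only on the other tapes. They are conditionally independent, and so
$$
\begin{aligned}
\mathbb P_x(E\cap E'\cap F\mid\mathcal F_u)
&\le\min\big\{\eta,\ \mathbb P_x(E\mid\mathcal F_u)\,\mathbb P_x(E'\mid\mathcal F_u)\big\}\\
&\le\sqrt{\eta\,\mathbb P_x(E\mid\mathcal F_u)\,\mathbb P_x(E'\mid\mathcal F_u)}.
\end{aligned}
$$
We have $\mathbb P_x(E)\le N\eta$ and $\mathbb P_x(E')\le s^2N\eta$. By the Cauchy–Schwarz inequality,
$$
\mathbb P_x(E\cap E'\cap F)\le sN\eta^{3/2}=s^{-163.5}.
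$$

If $E'$ does not occur, all lanes $g_{a,i}$ are alive at time $t-2$. Since all candidates fail, one of the following must then happen.

* Some $\Lambda_{a,t,n}$ fails. By Lemma 7 this contributes at most $s^{-197}$.
* All $\Lambda_{a,t,n}$ succeed and none of their states ignites. By (1) this contributes at most $(1-c)^s$.
* One of the runs started from their states breaks before time $N$. These states satisfy $[y]\subset F$, so this contributes at most $s\,\mathbb P_x(F)\,N\eta\le s^{-222}$.

Summing over $a$ and $t$ and adding Case 1, the total is $O(s^{-151.5})$. This is less than $s'^{-120}\sim s^{-150}$. So $\mathsf P(s')$ holds, and the induction is complete.

On $\bigcap_nI_{s_n}(x)$, the lanes at every scale are alive at their time $t_0$, so live states occur at arbitrarily large positions. Summing (2) over the scales proves Theorem 4. ∎

## 4. Proof of Theorem 3

Let $H(w,w')$ be the probability that a walk from $w$ visits $w'$ at some time in $[0,s^{50}]$. Call a state live if its position is reachable and $H(w,w')\le s^{-130}$ whenever $w,w'$ are the current vertices of two different tokens.

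Let $U$ be the endpoint of a walk of at least $s$ steps, or a stationary vertex. Then $U$, and each later position of a walk from $U$, takes any given value with probability at most $s^{-400}$. Hence, for every $w$,
$$
\mathbb E\,H(U,w)\le s^{-349},\qquad \mathbb E\,H(w,U)\le s^{-349}. \tag{4}
$$

Fix a live $x$, a token $a$, and $v\in\mathbb N^k$ with $v\le s^{50}$ and $v_b\ge s$ for $b\ne a$. Condition on $X^a$. Move the tokens one after another, with $a$ last, each token $b$ making $v_b$ steps. This gives a live state unless one of the following happens for some ordered pair of tokens.

* A token other than $a$ hits the vertex that the second token occupies in $x$. This has probability at most $s^{-130}$.
* The endpoint of a token other than $a$ lies on the path of the second token. This has probability at most $s^{-349}$.
* The two endpoints violate the condition on $H$. By (4), this has probability at most $s^{-219}$.

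So the probe consisting of all live extensions of $x$ at position $|x|+v$ succeeds with conditional probability at least $1-s^{-120}$. This gives (A) with $s_0=s$, $c=1/2$ and $I_s(x)=[x]$. Taking $v_a=z\geq1$ and all other $v_b=s$ gives (B).

By (4), the initial state is live with probability at least $1-1/s$. Theorem 4 finishes the proof. ∎

## 5. Proof of Theorem 1

Throughout this section $d$ is large, and $C$ denotes constants depending only on $\delta$. Put $s=s_0=d^2$, with $r$ and $\ell$ as before, and
$$
q=400,\qquad\Delta=\lceil8/\delta\rceil+1,\qquad R=3^{2q}\Delta,
$$
$$
\rho=\big\lceil\log d/\sqrt{\log\log d}\,\big\rceil,\qquad\rho'=4q(\rho+2).
$$
A state is live if its position is reachable. We verify (A) and (B) for a fixed live $x$. By the Markov property, we may regard $x$ as the starting configuration.

### 5.1 The pushing process

The following process is not always a legal schedule. Its parameter $v$ is either $0$ or a vector as in $\mathsf P(s)$.

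There is a *slot* at each time $1/k,2/k,\dots$, and the tokens own the slots in cyclic order. Let $n_b(t)$ be the number of moves that token $b$ makes up to and including time $t$. Token $b$ is *behind* at time $t$ if
$$
n_b(t)<\phi_b(t):=(t-R)_+\,\frac{v_b}{4\ell}.
$$
The owner of a slot is *kicked* in either of two cases:

* its last move was at least $\Delta-1$ time units ago;
* its last move was at least one time unit ago, and it was behind at the time of the previous slot.

For this rule only, the start counts as a move at time $0$. If there is no kick, nothing happens in the slot.

A kicked token is lifted from its vertex and lands on the next vertex of its walk. If that vertex is occupied, the occupant is *bumped*: it is lifted and lands on its own next vertex. This continues until a token lands on an empty vertex.

Such a slot *touches* vertices $w_0,w_1,\dots,w_n$, and its $i$th move goes from $w_{i-1}$ to $w_i$. We call $i$ the *index* of the touch $w_i$. The slot is a *jam* if some vertex is touched twice. A slot that is not a jam can be executed legally in reverse order.

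A *visit* is the stay of a token at a vertex. Visits include the *initial* ones and, if the process is stopped, the *final* ones. Three facts are immediate.

* **(F1)** Every visit lasts at most $\Delta$. A visit ended by a kick lasts at least $1$.
* **(F2)** Given the past, a landing is on any given vertex with probability at most $1/d$, and on an occupied vertex with probability at most $1-\delta$. For tokens other than $a$, this remains true given all of $X^a$.
* **(F3)** Up to time $R$, the process does not depend on $v$.

Fix a token $a$. Call a slot *calm* if it is not a jam and $a$ is not bumped in it. As long as a slot is calm, all its landings except possibly the first are by tokens other than $a$. A first landing by $a$ cannot spoil calmness, since $G$ has no loops. By (F2),
$$
\mathbb P_x(\text{the slot is not calm}\mid\text{past},X^a)\le\sum_{i\ge1}(1-\delta)^{i-2}\,\frac{i+1}{d}\le\frac Cd. \tag{5}
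$$

### 5.2 The precedence graph is locally sparse

Write $\mathrm{in}(p)$ and $\mathrm{out}(p)$ for the moves that begin and end a visit $p$. We define a directed multigraph $D$ whose nodes are the moves. If $p_1,p_2,\dots$ are the visits to a vertex in chronological order, then $D$ contains the *timeline*
$$
\mathrm{in}(p_1)\to\mathrm{out}(p_1)\to\mathrm{in}(p_2)\to\mathrm{out}(p_2)\to\cdots,
$$
with nonexistent moves omitted. The arcs $\mathrm{in}(p_i)\to\mathrm{out}(p_i)$ are *stays*. The arcs $\mathrm{out}(p_i)\to\mathrm{in}(p_{i+1})$ are *handovers*. Time does not decrease along an arc.

The handovers caused by bumps join the moves of each slot into a directed path, from the last move to the first. All other arcs are *links*. Contracting these paths gives a directed multigraph $\Gamma$ on the slots, whose edges are the links.

Links correspond exactly to pairs of consecutive touches of the same vertex. In particular, the jams are the nodes of $\Gamma$ that carry loops, and every directed cycle of $D$ lies within a jam.

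The *rank* of a connected multigraph is its number of edges, minus its number of nodes, plus one. Directions are ignored here. The *span* of a subgraph of $D$ or $\Gamma$ is the difference between its largest and smallest times.

The image in $\Gamma$ of a connected subgraph of $D$ has the same links and span, and at least the same rank. Indeed, completing the paths of the slots it meets cannot reduce the rank, and contracting them preserves the rank.

Call the process *tame* if, up to time $s^{51}$, the graph $\Gamma$ contains neither of the following:

* a directed path with $\rho$ links and span at most $R$;
* a connected subgraph with at most $\rho'$ links, span at most $R$ and rank at least $q$.

In a tame process each slot up to that time has fewer than $q$ loops. So each token moves at most $q$ times in it.

Call the start *clean* if, up to time $R$, the graph $\Gamma$ has no connected subgraph with at most $\rho'$ links and rank at least $2$.

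**Lemma 8.** Let $B$ be a connected directed multigraph with $m\ge1$ edges and degrees at most $2q$. Declare some edges to be *kick edges*, no two with the same head, and let $m_1$ be the number of other edges. Assign a slot to every node that is not the head of a kick edge.

With probability at most $C^md^{-m_1}$, there is a copy of $B$ in $\Gamma$ that uses the assigned slots and in which the kick edges are exactly the edges whose head touch has index $0$.

*Proof.* Prescribe also the indices of the touches at both ends of each edge. Let $i_\nu$ be the largest index at node $\nu$.

As the process runs, the only possible copy is identified step by step. A node either has an assigned slot, or its slot is the one that next touches the vertex at the tail of its kick edge. That touch must have index $0$. In both cases the slot is identified before its first landing.

In the slot of $\nu$, each landing that is the head of an edge must be on a vertex that is already known. Each other landing of index less than $i_\nu$ must be on an occupied vertex. Distinct links have distinct head touches. By (F2) and successive conditioning, the probability is at most
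$$
d^{-m_1}\prod_\nu(1-\delta)^{i_\nu-1-2q}.
$$
There are at most $2q$ indices at each node, so summing over them gives a factor $C$ per node. ∎

**Lemma 9.** The process is tame with probability at least $1-s^{-140}$. The start is clean with probability at least $1-d^{-1+o(1)}$.

*Proof.* Fix a time window of length $R+1$. It contains at most $Cd$ slots.

By (F1), a directed path with $\rho$ links and span at most $R$ has at most $R$ kick edges, so $m_1\ge\rho-R$. Its $m_1+1$ assigned slots are increasing, so they can be chosen in at most $(Cd)^{m_1+1}/m_1!$ ways. By Lemma 8, the window contains such a path with probability at most
$$
d\,C^\rho/(\rho-R)!=d^{-\omega(1)}.
$$

Next let $j\in\{2,q\}$. A connected graph of rank at least $j$ contains a connected subgraph of rank exactly $j$ with minimum degree at least $2$. That subgraph has degrees at most $2j$, since $\sum_\nu(\deg\nu-2)=2j-2$.

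With $m$ edges, there are at most $C^m$ such directed multigraphs together with a choice of kick edges: choose an unlabelled spanning tree, $j$ further edges, and the direction and type of each edge. The number of assigned nodes is $m_1-j+1$. So the window contains such a subgraph with at most $\rho'$ links with probability at most
$$
\sum_{m\le\rho'}C^md^{1-j}=d^{1-j+o(1)}.
$$
Taking $j=2$ proves the second claim. For the first, take $j=400$ and sum over $O(s^{51})=O(d^{102})$ windows. ∎

Define
$$
I(x)=\{\text{no jam up to time }R\}\ \cup\ \{\text{the start is clean and there is no deadlock}\}.
$$
By (F3), this event does not depend on $v$. It is determined by the first steps of the walks and by running the process until time $R$, or until some slot has two loops if that happens earlier. This reads at most $3Rk$ letters of each tape. Hence $I(x)\in\mathcal F_{|x|+r}$.

### 5.3 Repairing the jams

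**Lemma 10.** Suppose that the process is tame and $I(x)$ occurs. Stop it after a slot at time $t\le s^{51}$ such that there is no jam in $(t-R,t]$. Then the resulting state is live.

*Proof.* Restrict $D$ to the moves made so far. We will reorder the visits to each vertex, keeping an initial visit first and a final visit last, so that the new timelines form an acyclic digraph. Performing the moves in a topological order of that digraph is then a legal schedule with the same beginning and end.

**Step 1: growing clusters around the jams.** We build a subgraph $H$ of $D$, and call its connected components *clusters*. Initially there is one cluster for each jam, consisting of its moves and all arcs between them.

An *ear* is a nonempty walk in $D$ with the following properties. Its two ends, which may coincide, are in $H$. Its arcs are distinct and outside $H$, and so are its interior nodes. It traverses every arc forwards, except that its first and last arcs may be stays traversed backwards.

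An ear starting in a cluster $Q$ is *quick* if the time of its end minus the time of its start is at most $\operatorname{span}(Q)$. Add quick ears to $H$, one at a time, until none remains.

We claim that throughout this procedure every cluster has some rank $j$ with $1\le j<q$, and satisfies
$$
\operatorname{span}\le(3^j-3)\Delta,\qquad\#\text{links}\le(2j-1)(\rho+2). \tag{6}
$$
This holds initially by tameness.

Suppose we add a quick ear that starts at time $t_1$ in a cluster $Q$ of rank $j$. By (F1), its times lie in $[t_1-2\Delta,\ t_1+\operatorname{span}(Q)+\Delta]$. So $Q$ and the ear together have span at most $2\operatorname{span}(Q)+3\Delta\le R$. The interior of the ear is a directed path avoiding the jams. By tameness, the ear has at most $\rho+2$ links.

If the ear returns to $Q$, the new rank is $j+1$. If it ends in another cluster, of rank $j'$, the new rank is $j+j'$. In both cases (6) is preserved, since $2\cdot3^j+3^{j'}\le3^{j+j'}$ for $j,j'\ge1$.

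The new rank is less than $2q$. By (6), the new cluster has span at most $R$ and at most $\rho'$ links. Tameness now forces its rank to be less than $q$, which proves the claim.

In particular, every cluster contains a jam and has span at most $R-3\Delta$. Also, at the end every stay with both ends in $H$ belongs to $H$. Otherwise, traversed backwards, it would be a quick ear.

**Step 2: the new order.** At each vertex, split the chronological list of visits into *cells* by cutting at every handover that is not in $H$. By the last remark, the handovers inside a cell all lie in one cluster.

We will choose a total order $\prec$ on the tokens. Keep the cells in chronological order. Within each cell, sort the visits by $\prec$, keeping the visits of any one token in chronological order.

Every final visit begins at time at least $t-\Delta$, while all moves in $H$ have time at most $t-3\Delta$. So a final visit is alone in its cell and remains last.

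It remains to choose $\prec$ so that initial visits remain first. Suppose an initial visit is not alone in its cell. The corresponding cluster contains a move at time at most $\Delta$, so it lies within $[0,R]$. There is thus a jam by time $R$. Since $I(x)$ occurs, the start is clean and there is no deadlock. The cluster therefore has rank $1$, so it is a single jam with a single loop.

No token moves in two such jams. Otherwise its stays would give a directed path between them in $\Gamma$, with fewer than $\rho$ links. That path and the two loops would contradict cleanness. So we may order the tokens of each such jam separately.

Consider one of these jams. Let it touch $w_0,\dots,w_n$, with the single repetition $w_i=w_j$, $i<j$. Let $b_m$ be the token making its $m$th move. These tokens are distinct, except that $b_{j+1}=b_i$ when $i>0$.

Draw an arrow $b\to b'$ if $b$ lands on the vertex that $b'$ occupied at the beginning of the slot. The arrows are $b_j\to b_{i+1}$ and $b_m\to b_{m+1}$ for $1\le m<n$, $m\ne j$. Their only directed cycle is
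$$
b_{i+1}\to b_{i+2}\to\dots\to b_j\to b_{i+1}.
$$
We need $b'\prec b$ only for those arrows $b\to b'$ for which $b'$ began the slot on its initial visit. If this applied to every arrow of the cycle, those tokens would form a deadlock. So the requirements are acyclic, and a suitable order $\prec$ exists.

**Step 3: acyclicity.** Suppose the new timelines contain a directed cycle. Label each move by its token and its number along that token's walk, and order the labels lexicographically using $\prec$. Stays, and new handovers within a cell, strictly increase the label. So the cycle uses a handover between different cells.

Replace each arc of the cycle by the path joining its ends along the old timeline of the same vertex. We obtain a closed walk in $D$ with two properties.

* It traverses some handover that is not in $H$.
* It moves backwards only within cells of at least two visits. So every arc traversed backwards is either in $H$, or is a stay with an end in $H$.

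The walk meets $H$, since otherwise it would be a closed directed walk avoiding the jams. Cut it whenever it is at a node of $H$. The interior of each piece is a directed walk avoiding the jams, so it has distinct nodes. Each piece is therefore an arc of $H$, or a stay traversed there and back, or an ear. By the first property, at least one piece is an ear.

Between two successive ears, all cut points lie in one cluster $Q$. So time decreases by at most $\operatorname{span}(Q)$ over this part of the walk. The next ear starts in $Q$ and is not quick, so it increases time by more than $\operatorname{span}(Q)$. The total change of time around the closed walk is then positive, a contradiction. ∎

### 5.4 Verifying the criterion

The process reads a letter only when it makes the corresponding move. Hence, for any stopping rule, the states at which the process can stop have disjoint events. Those that are live and lie in a given box form a probe.

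Put $R'=R+q+1$. With $C$ as in (5), choose $c=c(\delta)\in(0,1/2]$ such that
$$
(1-C/d)^{(R+R'\Delta)d}\ge2c\quad\text{for all large }d.
$$

**Condition (A).** Take $I_s(x)=I(x)$. By (5), $\mathbb P_x(I(x)\mid X^a)\ge2c$.

Let $\|v-\ell\|_\infty\le3sr$, and run the process with parameter $v$. After time $R$, every $\phi_b$ has slope $1/4+o(1)$. We first show that the tokens stay close to these targets.

A token that remains behind moves at least once in every two time units. Counting from the last time it was not behind gives
$$
n_b(t)\ge\phi_b(t)-2. \tag{7}
$$

For an upper bound, assume tameness. Then there are at most $5\ell qk^2\le s^{44}$ landings up to time $5\ell$. By (F2), Azuma's inequality and a union bound, the following holds except with probability $s^{-\omega(1)}$: among the first $s^{44}$ landings, any $n$ consecutive ones bump any given token at most $n/d+s^{23}$ times. Assume this too.

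Fix a slot time $t\in[R,5\ell]$. Let $b$ maximize $n_b(t)-\phi_b(t)$, and call the maximum $Z$. Let $t'$ be the last slot time in $[R,t]$ at which $b$ is behind, or $R$ if there is none. Then $n_b(t')\le\phi_b(t')+qRk$.

During $(t',t]$, token $b$ is kicked at most $2+\delta(t-t')/8$ times. By (7), the total number of landings in that interval is at most
$$
k\big[(1/4+o(1))(t-t')+Z+2\big].
$$
Adding the kicks and bumps of $b$, and using $k/d\le1-\delta$, we get
$$
Z\le qRk+2+s^{23}+(1-\delta)(Z+2)+(t-t')\Big[\frac\delta8+\frac{1-\delta}4-\frac14+o(1)\Big].
$$
The last bracket is negative. Hence $Z\le s^{24}$.

Stop at the first integer time $t\in[4\ell+R+10,\ 4\ell+s]$ for which there is no jam in $(t-R,t]$. By (5), applied to disjoint intervals of length $R$, such a time exists except with probability $e^{-\Omega(s)}$. At that time, (7) and the bound on $Z$ give $v_b\le n_b(t)\le v_b+r$ for all $b$. If $I(x)$ occurs, the state is live by Lemma 10.

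By Lemma 9, the exceptional events have total probability at most $s^{-120}$. This proves (A).

**Condition (B).** Kick token $a$ once. By (5), this slot is calm with conditional probability at least $1-C/d$ given $X^a$. A calm slot can be executed legally and moves each token at most once. Hence $S^a_1(x)\ge c$.

Now run the process with $v=0$, and let $1\le z\le s^{50}$. Let $\theta$ be the first time, possibly $0$, at which $n_a\ge z-R'$. Let $E_z$ be the event that all slots in $(0,R]\cup(\theta,\theta+R'\Delta]$ are calm. Whether a slot belongs to this set is known before the slot begins. So (5) gives
$$
\mathbb P_x(E_z\mid X^a)\ge2c.
$$

Stop after the first slot at which $n_a\ge z$. Suppose that $E_z$ occurs and the process is tame. During $(\theta,\theta+R'\Delta]$, token $a$ moves only by kicks, one step at a time, at intervals between $1$ and $\Delta$. So we stop within this interval, with $n_a=z$ exactly.

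If $\theta=0$, no jam has occurred before the stop. Otherwise $n_a(\theta)\le z-R'-1+q=z-R-2$, so we stop after time $\theta+R$. In both cases Lemma 10 shows that the state is live. We stop by time $z\Delta$, so each token has made at most $qkz\Delta\le sz$ moves.

Therefore, simultaneously for all $z\le s^{50}$,
$$
S^a_z(x)\ge2c-\mathbb P_x(\text{not tame}\mid X^a).
$$
By Lemma 9 and Markov's inequality, the right side is below $c$ with probability at most $s^{-140}/c\le1/s$. This proves (B).

**Conclusion.** Apply Theorem 4 to the initial state $x$. The probability that $I(x)$ occurs but the walks are not schedulable is at most $2/d^2$. By Lemma 9, the probability that there is no deadlock but $I(x)$ fails is at most $d^{-1+o(1)}$. This gives the first assertion of Theorem 1. The second follows from $\mathbb P_x(I(x))\ge2c$. ∎
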